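\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\parskip=\medskipamount
\def\RP{{\bf RP}^2}
\def\R{{\bf R}}

\title{Real Zeros of Nonnegative Forms and Cubature Formulae}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Petrovsky's inequality of 1938 implies that a nonnegative ternary form of degree
$2k$ with finitely many real zeros has at most $\frac32k(k-1)+1$ of them. We prove
that this number is attained for every $k$, which solves a problem of Choi, Lam
and Reznick. We then show that for $k\ge4$ the same number is the exact
Carath\'eodory number of the moment problem of degree $2k$ on the projective
plane. This determines how many nodes positive cubature can require in two
dimensions. For $q\ge4$, every even weight on the sphere has a formula of degree
$2q+1$ with at most $3q(q-1)+2$ nodes. Every weight in the plane whose moments
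avoid a set of measure zero has one with at most $\frac12(3q^2+q+4)$ nodes.
Neither bound can be lowered. In particular, the commuting extensions that
produce plane cubature formulae can be forced to be asymptotically three times as
large as the matrices they extend, and no larger.
\end{abstract}

\section{Introduction}

On the line, $q+1$ nodes with positive weights suffice to integrate all
polynomials of degree $2q+1$, whatever the weight function. This paper is about
the number that replaces $q+1$ in two dimensions. Degani, Schiff and Tannor
\cite{dst} showed that the least number of nodes for a given weight is the least
size of certain commuting extensions of two $n\times n$ matrices, where
$n=\frac12(q+1)(q+2)$, and they raised the problem of predicting this size.
M\"oller's lower bound \cite{mol} is asymptotic to $n$, counting parameters
suggests $\frac43n$, and Tchakaloff's theorem \cite{tch} guarantees about $4n$.
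Riener and Schweighofer \cite{rs} lowered the guarantee to about $3n$ by finding
the nodes among the zeros of a nonnegative polynomial.

Whether their bound is of the right size depends on an older question, studied by
Choi, Lam and Reznick \cite{clr}: if a nonnegative ternary form of degree $2k$
has finitely many zeros in the real projective plane, how many can it have?
Petrovsky's inequality \cite{pet} gives the upper bound
\begin{equation}\label{beta}
\beta_k=\frac32k(k-1)+1=k^2+\binom{k-1}{2}.
\end{equation}
Sums of squares reach $k^2$. The forms in \cite{clr} reach about
$\frac{10}9k^2$, and those of Brugall\'e, Degtyarev, Itenberg and Mangolte
\cite{bdim} about $\frac43k^2$. As far as we know this is the best previous
construction, and the exact answer was known only for $k\le4$. Our main result is
that {\em the answer is $\beta_k$ for every $k$}.

The two terms on the right of (\ref{beta}) count two kinds of zeros. In section 2
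we perturb the square of a form $\Gamma$ of degree $k$ by a form $G$ of degree
$2k$. Under suitable sign conditions we get one zero from each point where the
curve $G=0$ touches the curve $\Gamma=0$, and one from each isolated real point
of $\Gamma=0$. Perturbing squares goes back to Hilbert \cite{hil,rez07}; for
sextics with nine prescribed zeros on a cubic, and a tenth zero elsewhere, see
Kunert and Scheiderer \cite{ks}. The difficulty is to make both counts maximal at
once. Section 3 does this with an explicit pair $\Gamma,G$ built from one of
Zolotarev's rational functions. Matching the critical values of functions of
separate variables is a familiar way to make singular points, as in Chmutov's
surfaces \cite{chm}. What is special here is that a single sextic, made of four
lines and a conic, separates all the isolated points of our curve from its real
arcs, in every degree.

Section 4 determines the largest number of point evaluations needed to represent
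a positive functional on forms of degree $2k$. Upper and lower bounds for such
Carath\'eodory numbers have been derived from zeros of nonnegative polynomials in
\cite{rs,dds,ddk}. We follow that method and add a topological step, which saves
the last node. Section 5 turns to cubature. Subsection 5.1 treats the sphere,
subsection 5.2 the plane, and subsection 5.3 the consequences for commuting
extensions. In the plane our exact upper bound excludes a null set of moment
data, while the asymptotic statement has no exceptions. Section 6 contains
examples and section 7 some open questions.

\section{Zeros of Nonnegative Forms}

We write ${\cal H}_m$ for the space of real forms of degree $m$ in three
variables. Zeros are counted in $\RP$. A zero of a nonnegative form is
{\em nondegenerate} if the Hessian there, in an affine chart, is positive
definite. A finite subset of $\RP$ is {\em independent in degree $m$} if the forms
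in ${\cal H}_m$ take arbitrary values at representatives of its points. We use
the following known result.

\noindent{\bf Theorem 1} (Petrovsky \cite{pet}; see \cite{rs,bdim} for this
formulation). A nonnegative form of degree $2k$ with finitely many zeros has at
most $\beta_k$ zeros.

A {\em solitary node} of a real curve $\Gamma=0$ is a real singular point at which
the Hessian of $\Gamma$, in an affine chart, is definite. It is an isolated point
of the real curve.

\noindent{\bf Definition.} Forms $\Gamma\in{\cal H}_k$ and $G\in{\cal H}_{2k}$ are
an {\em admissible pair with $\nu$ nodes} if
\begin{enumerate}
\item[(a)] the singular points of the complex curve $\Gamma=0$ (the zeros of the
gradient of $\Gamma$) are $\nu$ solitary nodes $p_1,\ldots,p_\nu$;
\item[(b)] $G<0$ at each $p_a$, and $G\ge0$ at all other real points of the curve;
\item[(c)] the complex curves $\Gamma=0$ and $G=0$ meet in exactly $k^2$ points
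$r_1,\ldots,r_{k^2}$, each real and of intersection multiplicity two.
\end{enumerate}

\noindent{\bf Theorem 2.} If there is an admissible pair of degrees $k,2k$ with
$\nu$ nodes, then there is a nonnegative form of degree $2k$ with exactly
$k^2+\nu$ zeros. Its zeros are nondegenerate and independent in degree $2k$.

\noindent We need a lemma, whose first half is classical.

\noindent{\bf Lemma 1.} For an admissible pair, the $p_a$ are independent in
degree $k$, and the $p_a$ and $r_i$ together are independent in degree $2k$.

\noindent{\bf Proof} (of lemma 1). By (a) the complex curve $X=\{\Gamma=0\}$ is
reduced and has only ordinary double points. Let $\pi:Y\to X$ be its
normalization, which we do not assume connected, and let $\Delta$ be the sum of
the $2\nu$ points above the nodes. The ideal sheaf of the nodes on $X$ is
$\pi_*{\cal O}_Y(-\Delta)$, and adjunction gives
$\omega_Y=\pi^*{\cal O}(k-3)(-\Delta)$. Every section of ${\cal O}_X(m)$ comes
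from a form of degree $m$. So the two assertions hold for complex forms provided
$H^1$ vanishes for the line bundles
\[
\omega_Y\otimes\pi^*{\cal O}(3),\qquad
\omega_Y\otimes\pi^*{\cal O}(k+3)\Bigl(-\sum r_i\Bigr).
\]
By (b) and (c) the $r_i$ are smooth points and $2\sum r_i$ is the divisor of $G$.
Hence, above a component of $X$ of degree $e$, each bundle is $\omega_Y$ tensored
with a bundle of degree $3e>0$. Serre duality gives the vanishing. The points are
real, so taking real parts gives the result for real forms. $\bullet$

\noindent{\bf Proof} (of theorem 2). Work in an affine chart containing all the
$p_a$ and $r_i$. Choose $\sigma_a=\pm1$ so that $\sigma_a\Gamma$ has positive
definite Hessian at $p_a$. Lemma 1 supplies $H_a\in{\cal H}_k$ and
$K_i\in{\cal H}_{2k}$ with
\[
H_a(p_b)=\sigma_a\delta_{ab},\qquad K_i(r_j)=\delta_{ij},\qquad K_i(p_a)=0.
\]
Put
\begin{equation}\label{F}
\Gamma_*=\Gamma+\epsilon\sum_a s_aH_a,\qquad G_*=G+\sum_i t_iK_i,\qquad
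F=\Gamma_*^2+\epsilon^2G_*.
\end{equation}
The parameters $(\epsilon,s,t)$ range over a small neighborhood of the base point
$(0,s^0,0)$, where $s^0_a=\sqrt{-G(p_a)}$.

\noindent{\em Near $p_a$.} Fix a closed disc centered at $p_a$ on which $G<0$ and
$\sigma_a\Gamma$ has positive definite Hessian. On this disc
\[
F=\Phi_a\bigl(\Phi_a+2\epsilon\sqrt{-G_*}\bigr),\qquad
\Phi_a=\sigma_a\Gamma_*-\epsilon\sqrt{-G_*}.
\]
The function $\Phi_a$ has positive definite Hessian throughout the disc. It has a
critical point depending analytically on the parameters, equal to $p_a$ when
$\epsilon=0$. The critical value vanishes when $\epsilon=0$, so it equals
$\epsilon\,m_a(\epsilon,s,t)$ with $m_a$ analytic. Differentiating with respect to
$\epsilon$ gives
\begin{equation}\label{m}
m_a(0,s,t)=s_a-s_a^0.
\end{equation}
If $\epsilon>0$ and $m_a=0$, then $\Phi_a\ge0$ and the second factor of $F$ is
positive. Thus $F$ is nonnegative on the disc and has exactly one zero there,
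which is nondegenerate.

\noindent{\em Near $r_i$.} Choose an affine function $\xi$ vanishing at $r_i$ such
that $(\xi,\Gamma)$ are local coordinates. For parameters near the base point,
$\xi$ and $\eta=\Gamma_*$ are also coordinates. They range over a fixed square
$|\xi|,|\eta|\le\rho$, whose preimage contains a fixed neighborhood of $r_i$.
Write $G_*=g(\xi,\eta)$, where $g$ also depends analytically on the parameters.
By (b) and (c), $g_{\xi\xi}(0,0)>0$ at the base point, so we may assume
$g_{\xi\xi}\ge c>0$ on the square. The Hessian of $F=\eta^2+\epsilon^2g$ has
$F_{\eta\eta}>0$ and determinant at least $2c\epsilon^2-O(\epsilon^4)$. It is
therefore positive definite on the square for small $\epsilon>0$.

For $\epsilon\ne0$ the critical points of $F$ are the solutions of
\[
g_\xi=0,\qquad 2\eta+\epsilon^2g_\eta=0.
\]
At the base point this system has the nonsingular solution $(0,0)$, which
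continues analytically in the parameters. The value of $F$ at the solution is
$\epsilon^2\mu_i$, where $\mu_i=g+\frac14\epsilon^2g_\eta^2$ is analytic. When
$\epsilon=0$, $\mu_i$ is the minimum of $G_*$ along the curve $\Gamma=0$ near
$r_i$. Hence
\begin{equation}\label{mu}
\mu_i(0,s,t)=t_i+O(|t|^2).
\end{equation}
If $\epsilon>0$ and $\mu_i=0$, convexity shows that $F$ is nonnegative on the
square and has exactly one zero there, which is nondegenerate.

\noindent{\em Choice of parameters.} By (\ref{m}) and (\ref{mu}), the functions
$m_a,\mu_i$ vanish at the base point, and their Jacobian with respect to $(s,t)$
is the identity there. The implicit function theorem gives
$s(\epsilon)\to s^0$ and $t(\epsilon)\to0$ for which they all vanish.

\noindent{\em The rest of $\RP$.} Now evaluate forms at unit vectors. On the
compact set left after removing fixed open neighborhoods of the $p_a$ and $r_i$,
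conditions (b) and (c) give $\max(|\Gamma|,G)\ge c'>0$. For small $\epsilon>0$,
each point of this set therefore has $|\Gamma_*|\ge c'/2$ or $G_*\ge c'/2$. Since
$G_*$ is bounded, $F>0$ in either case.

Thus $F$ is nonnegative and has exactly $k^2+\nu$ zeros. As $\epsilon\to0$ they
tend to the $p_a$ and $r_i$. Independence is an open condition, so the last
assertion follows from lemma 1. $\bullet$

\section{A Special Family of Curves}

By (\ref{beta}), we need an admissible pair with $\binom{k-1}2$ nodes. We build it
from a function of one variable. The function is classical, being Zolotarev's
function for a particular modulus \cite{akh}, but we derive the properties we use.

\noindent{\bf Lemma 2.} For each $k\ge1$ there are a real rational function $R$ of
degree $k$ and real numbers
\[
b_k<\cdots<b_1<b_0<a_0<a_1<\cdots<a_k
\]
with the following properties.
\begin{enumerate}
\item[(i)] For even $j$, $R(a_j)=0$ and $R(b_j)=-1$. For odd $j$, $R(a_j)=1$ and
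$R(b_j)=\infty$. No other point of the Riemann sphere is mapped to $0,\pm1$ or
$\infty$.
\item[(ii)] The critical points of $R$ are the $a_j$ and $b_j$ with $0<j<k$, each
of local degree two.
\item[(iii)] $R$ maps each interval $(a_j,a_{j+1})$ onto $(0,1)$, each
$(b_{j+1},b_j)$ onto $(-\infty,-1)$, and $(b_0,a_0)$ onto $(-1,0)$. It maps the
remaining arc, from $a_k$ through $\infty$ to $b_k$, onto $(-1,0)$ or
$(1,\infty)$.
\end{enumerate}

\noindent{\bf Proof.} By the rotational symmetry of the square, there is a
conformal map $\phi$ from the unit square onto the upper half plane sending the
corners $0,1,1+i,i$ to $0,1,\infty,-1$. Repeated reflection extends $\phi$ to a
meromorphic function on ${\bf C}$. It takes values in $\R\cup\{\infty\}$ exactly
on the lines of the integer grid. It takes the values $0,\pm1,\infty$ exactly at
the vertices of the grid, where its local degree is two.

Let $\psi$ map the rectangle $0<{\rm Re}\,z<k$, $0<{\rm Im}\,z<1$ conformally onto
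the upper half plane, with $\psi(k+\frac i2)=\infty$. Put $a_j=\psi(j)$,
$b_j=\psi(j+i)$ and $R=\phi\circ\psi^{-1}$. Then $R$ is meromorphic in the upper
half plane, and has continuous boundary values in $\R\cup\{\infty\}$. By
reflection it is a real rational function. Properties (i) and (iii) are read off
from the values of $\phi$ on the grid.

The map $\psi$ extends conformally across the open sides of the rectangle. Each
value in $(0,1)$ is taken by $\phi$ exactly $k$ times in the closed rectangle,
always simply and on the bottom side. So $R$ has degree $k$. It has local degree
two at the $2k-2$ points listed in (ii), and the Riemann--Hurwitz formula leaves
room for no other critical points. $\bullet$

We identify the complex projective plane with the set of unordered pairs
$\{x,y\}$ of points of the Riemann sphere, by $\{x,y\}\mapsto(1:x+y:xy)$. A real
point is a pair of real points or a pair of complex conjugates. A real symmetric
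polynomial of degree at most $m$ in each of $x,y$ has total degree at most $m$ in
$x+y$ and $xy$, and so defines an element of ${\cal H}_m$. In particular
\[
L_c=(x-c)(y-c)
\]
defines the line consisting of the pairs $\{c,y\}$, and $(x-y)^2$ defines the
conic consisting of the pairs $\{x,x\}$.

Let $k\ge3$. Write $R=U/V$ with $U,V$ coprime real polynomials. Put
\[
f(x)=(x-a_0)(x-a_k)(x-b_0)(x-b_k),
\]
and choose distinct $c_1,\ldots,c_{k-3}$ in $(b_0,a_0)$. Define
$\Gamma\in{\cal H}_k$ and $G\in{\cal H}_{2k}$ by
\begin{align}
\Gamma&=U(x)V(y)+V(x)U(y),\label{Gamma}\\
G&=-(x-y)^2f(x)f(y)\,L_{c_1}^2\cdots L_{c_{k-3}}^2.\label{G}
\end{align}
The curve $\Gamma=0$ consists of the pairs with $R(y)=-R(x)$, where
$-\infty=\infty$.

\noindent{\bf Theorem 3.} The forms (\ref{Gamma}) and (\ref{G}) are an admissible
pair with $\binom{k-1}2$ nodes.

\noindent{\bf Proof.} {\em Condition (a).} Near a point of the curve, $\Gamma$ is a
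nonvanishing function times $R(x)+R(y)$, or times $1/R(x)+1/R(y)$ if the values
are infinite.

Consider first a point $\{c,c\}$ of the curve. Then $R(c)$ is $0$ or $\infty$.
Put $u=x-c$ and $v=y-c$, and expand $R(x)$ or $1/R(x)$ as
$\gamma_1u+\gamma_2u^2+\cdots$. By (ii), $\gamma_1$ and $\gamma_2$ are not both
zero. In the local coordinates $u+v$ and $uv$, the equation of the curve has
linear part $\gamma_1(u+v)-2\gamma_2uv$. So the point is smooth.

At a point with $x\ne y$, local parameters at $x$ and $y$ are coordinates on the
plane. The point is therefore singular exactly when $x$ and $y$ are both critical
points of $R$. By (i) and (ii), the singular points are
\begin{equation}\label{nodes}
\{a_i,a_j\}\ \ (i,j\mbox{ even}),\qquad \{b_i,b_j\}\ \ (i,j\mbox{ odd}),\qquad
\{a_i,b_j\}\ \ (i\mbox{ odd},\ j\mbox{ even}),
\end{equation}
with $0<i,j<k$ and $i\ne j$. There is one for each two-element subset of
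$\{1,\ldots,k-1\}$. By (iii), in the first case $R$ has a local minimum at both
points. In the second case $1/R$ has a local maximum at both, and in the third
$R$ has a local maximum at both. These extrema are nondegenerate by (ii). So all
the points (\ref{nodes}) are solitary nodes.

\noindent{\em Condition (b).} The quartic $f$ is negative on
$(b_k,b_0)\cup(a_0,a_k)$, and this set contains every critical point of $R$. At a
node we thus have $f(x)f(y)>0$, $(x-y)^2>0$ and $L_{c_l}\ne0$. Hence $G<0$.

Every other real point of the curve lies on a smooth real arc, so it suffices to
prove $G\ge0$ outside a finite set. The curve meets the line of pairs containing
any given point in a finite set. We may therefore assume that $x$ and $y$ are
finite and different from all the $a_j,b_j$. If $y=\bar x$, then
\[
-(x-y)^2f(x)f(y)=4({\rm Im}\,x)^2|f(x)|^2\ge0.
\]
If $x$ and $y$ are real, we use the fact, immediate from (iii), that $f$ has the
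same sign as $R(R^2-1)$. This expression is odd in $R$. So $R(y)=-R(x)$ forces
$f(x)f(y)<0$, and again $G\ge0$.

\noindent{\em Condition (c).} Let $E=\{a_0,a_k,b_0,b_k\}$, and let $C$ be the set
of critical points of $R$. The fibers of $R$ over $0,\pm1,\infty$ consist of
points of $E$, with multiplicity one, and points of $C$, with multiplicity two.

On the line $L_c=0$, parametrized by $y$, the zeros of $\Gamma$ are the fiber of
$R$ over $-R(c)$, with multiplicities. On the conic, parametrized by $x$, we have
$\Gamma=2U(x)V(x)$, whose zeros are the fibers over $0$ and $\infty$. The sextic
$(x-y)^2f(x)f(y)=0$ is the union of the conic and the four lines $L_e=0$,
$e\in E$. Its intersections with $\Gamma=0$ are therefore of the following four
kinds, where $e,e'$ are distinct elements of $E$ and $c\in C$:
\begin{center}
\begin{tabular}{c|l|c}
point & components through it & multiplicity\\ \hline
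$\{e,c\}$ & $L_e$ & $2$\\
$\{c,c\}$ & the conic & $2$\\
$\{e,e'\}$ & $L_e$ and $L_{e'}$ & $1+1$\\
$\{e,e\}$ & $L_e$ and the conic & $1+1$
\end{tabular}
\end{center}
Every one is real and has total multiplicity two. By B\'ezout's theorem there are
$3k$ of them.

Finally, $-R(c_l)\in(0,1)$. So the line $L_{c_l}=0$ meets the curve in $k$ simple
real points $\{c_l,y\}$, one with $y$ in each interval $(a_j,a_{j+1})$. These
points lie on no other component of $G=0$, and each has multiplicity two because
$L_{c_l}$ is squared in $G$. Altogether we have $3k+k(k-3)=k^2$ points. $\bullet$

We can now state the main result.

\noindent{\bf Theorem 4.} For every $k\ge1$, the largest finite number of zeros of
a nonnegative ternary form of degree $2k$ is
\[
\beta_k=\frac32k(k-1)+1.
\]
It is attained by a form whose zeros are nondegenerate and independent in degree
$2k$.

\noindent{\bf Proof.} The upper bound is theorem 1. For $k\ge3$ the form is given
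by theorems 2 and 3, together with (\ref{beta}). For $k=1,2$ take $x_1^2+x_2^2$
and $(x_1^2-x_0^2)^2+(x_2^2-x_0^2)^2$. $\bullet$

\section{The Length of a Positive Functional}

For $z\in\RP$ let $e_z\in{\cal H}_{2k}^*$ be evaluation at a unit vector
representing $z$. Let ${\cal C}_k$ be the convex cone generated by the $e_z$.

\noindent{\bf Definition.} A {\em representation} of $\lambda\in{\cal C}_k$ is an
expression $\lambda=\sum_{\alpha=1}^Nw_\alpha e_{z_\alpha}$ with distinct nodes
$z_\alpha$ and weights $w_\alpha>0$. The {\em length} of $\lambda$ is the least
possible $N$.

The weights in any representation add up to $\lambda(|x|^{2k})$. By compactness,
the functionals of length at most $N$ therefore form a closed set. By
Carath\'eodory's theorem ${\cal C}_k$ is closed as well, and it contains
integration against every finite positive measure on $\RP$.

\noindent{\bf Theorem 5.} For every $k\ge1$, some $\lambda\in{\cal C}_k$ has length
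$\beta_k$. For $k\ge4$, every $\lambda\in{\cal C}_k$ has length at most $\beta_k$.

\noindent For the upper bound we first deal with the boundary of the cone, by
arguments of the kind used in \cite{rs,dds}.

\noindent{\bf Lemma 3.} Let $X\subset\RP$ be the zero set of a form $H$ of degree
$j$ which is irreducible over $\R$, and let $p\in X$. A functional which has a
representation with nodes in $X$ has one with at most $kj$ nodes other than $p$.

\noindent{\bf Proof.} Call the functional $\lambda$, and let ${\cal C}_X$ be the
closed cone generated by the $e_z$ with $z\in X$. Take the largest $c\ge0$ for
which $\lambda'=\lambda-ce_p\in{\cal C}_X$. Then $\lambda'$ is not in the relative
interior of ${\cal C}_X$. So there is $F\in{\cal H}_{2k}$, nonnegative and not
identically zero on $X$, with $\lambda'(F)=0$. A representation of $\lambda'$ with
nodes in $X$ uses only common zeros of $F$ and $H$.

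These two forms are coprime. Each real common zero has intersection multiplicity
at least two: this is automatic at a singular point of $H=0$, and at a smooth
point it follows from $F\ge0$ on $X$. B\'ezout's theorem leaves at most $kj$ such
points. $\bullet$

\noindent{\bf Lemma 4.} Let $k\ge4$. A functional on the boundary of ${\cal C}_k$
has length at most $\beta_k$. If its length is $\beta_k$, it has only one
representation.

\noindent{\bf Proof.} There is a nonnegative form $F\ne0$ on which the functional
$\lambda$ vanishes. Every node of every representation of $\lambda$ is a zero of
$F$.

Suppose $F$ has finitely many zeros. Theorem 1 gives the bound. If there are two
different representations, we move along the line through their weight vectors
until a weight vanishes. This happens because the sum of the weights is fixed. It
shows that the length is less than $\beta_k$.

Suppose $F$ has infinitely many zeros. We show that the length is then less than
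$\beta_k$. Let $H_1,\ldots,H_m$ be the distinct real irreducible factors of $F$
with infinitely many real zeros, and let $j$ be the sum of their degrees. Each
$H_l$ changes sign at a smooth real point lying on no other factor, so it occurs
in $F$ to an even power. Thus $1\le j\le k$. The remaining factor of $F$ is
nonnegative, has degree at most $2(k-j)$, and has finitely many zeros. There are
at most $\beta_{k-j}$ of these if $j<k$, and none if $j=k$.

Divide the nodes of a representation among these zeros and the curves $H_l=0$,
and apply lemma 3 on each curve. Group the curves that are lines into pairs, with
at most one left over, and use the intersection point of each pair as the point
$p$ for both lines. At most $\lceil j/2\rceil$ different points $p$ are then used,
so the curves need at most $kj+\lceil j/2\rceil$ nodes in all. For $j<k$,
\[
\beta_k-\beta_{k-j}=\tfrac32j(2k-j-1)\ge\tfrac32jk\ge kj+2j>kj+\lceil j/2\rceil.
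\]
For $j=k$ we have $\beta_k-k^2=\frac12k(k-3)+1>\lceil k/2\rceil$. In both cases
the length is less than $\beta_k$. $\bullet$

\noindent{\bf Proof} (of theorem 5). Let $F$ be the form of theorem 4, with zeros
$z_\alpha$. Let $\lambda$ be any combination of all the $e_{z_\alpha}$ with
positive weights. Since $\lambda(F)=0$, a representation of $\lambda$ can use only
the $z_\alpha$. Since they are independent, its weights are determined. So
$\lambda$ has exactly one representation, and its length is $\beta_k$.

Now let $k\ge4$, and suppose $\lambda\in{\cal C}_k$ has length greater than
$\beta_k$. By lemma 4 it is an interior point. For $p$ in the unit sphere $S^2$,
let $c(p)>0$ be the largest number such that
\[
\lambda_p=\lambda-c(p)e_p\in{\cal C}_k.
\]
The function $c$ is continuous, because $1/c(p)$ is the value at $-e_p$ of the
Minkowski functional of ${\cal C}_k-\lambda$. The functional $\lambda_p$ is on the
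boundary, and its length is at least $\beta_k$. By lemma 4 it has a unique
representation, whose set of nodes $Z_p$ has $\beta_k$ elements. The point of
$\RP$ defined by $p$ is not in $Z_p$, since otherwise $\lambda$ would have length
at most $\beta_k$.

The set $Z_p$ depends continuously on $p$. Indeed, let $p_m\to p$. Any
subsequential limit of the nodes and weights of $\lambda_{p_m}$ expresses
$\lambda_p$ with $\beta_k$ terms, and so must be its unique representation. It
follows that
\[
\{(p,z)\in S^2\times S^2:\ z\mbox{ represents a point of }Z_p\}
\]
is a covering space of $S^2$ with $2\beta_k$ sheets. The sphere is simply
connected, so this covering has a continuous section $z(p)$, and $z(p)\ne\pm p$.
Then $p\times z(p)$ is a continuous tangent vector field on $S^2$ with no zeros,
which is impossible. $\bullet$

\noindent{\bf Notes:} (1) Associate to $\lambda$ the form
$\xi\mapsto\lambda((\xi\cdot x)^{2k})$. Theorem 5 then says that, for $k\ge4$,
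every sum of $2k$th powers of real linear forms in three variables is a sum of at
most $\beta_k$ such powers, and that this is best possible. (2) The restriction
$k\ge4$ is needed. For $k=1,2,3$ the rotation invariant functional has length
$3,6,11$ \cite{rez92}, while $\beta_k=1,4,10$.

\section{Cubature Formulae and Nonnegative Forms}

A weight function is a nonnegative function with finite moments and positive
integral. A {\em formula of degree $D$} for the weight $w$ is an identity
\[
\int w(x)\,h(x)\,dx=\sum_{\alpha=1}^Nw_\alpha h(x_\alpha),\qquad w_\alpha>0,
\]
valid for all polynomials $h$ of degree at most $D$. Only positive weights
$w_\alpha$ are considered. In the plane, as in \cite{dst,rs}, the nodes may lie
outside the region of integration. Our lower bounds hold all the more if they are
required to lie inside.

\subsection{Cubature on the Sphere}

\noindent{\bf Theorem 6.} Let $q\ge4$. Every weight on $S^2$ with $w(-x)=w(x)$ has
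a formula of degree $2q+1$ with at most $3q(q-1)+2$ nodes. For some smooth
positive even weight, no formula of this degree has fewer nodes.

\noindent{\bf Proof.} On the sphere, the polynomials of degree at most $2q+1$ form
the space ${\cal H}_{2q}\oplus{\cal H}_{2q+1}$. By theorem 5, the integral on
${\cal H}_{2q}$ has a representation with at most $\beta_q$ nodes. Share each of
its weights equally between the two unit vectors representing the node. The
resulting formula has at most $2\beta_q$ nodes. It vanishes on ${\cal H}_{2q+1}$,
as does the integral.

Conversely, let $F$ be the form of theorem 4 with $k=q$. Let $\mu$ have unit mass
at each of its $2\beta_q$ zeros $\pm z_\alpha$ on the sphere. The $z_\alpha$ are
independent in degree $2q$. Multiplying by a linear form that vanishes at none of
them shows that they are independent in degree $2q+1$. Hence
${\cal H}_{2q}\oplus{\cal H}_{2q+1}$ takes arbitrary values at the points
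$\pm z_\alpha$. Since $\int F\,d\mu=0$, the only formula of degree $2q+1$ for
$\mu$ is $\mu$ itself. By compactness, the functionals given by formulae with
fewer than $2\beta_q$ nodes form a closed set. So any smooth positive even weight
with moments close enough to those of $\mu$ has the required property. $\bullet$

\subsection{Cubature in the Plane}

Let ${\cal P}_D$ be the space of polynomials of degree at most $D$ in two
variables. Integration against a weight defines its {\em moment functional} in
${\cal P}_D^*$. Homogenization identifies ${\cal P}_{2q}$ with ${\cal H}_{2q}$.
Evaluation at $x\in\R^2$ then becomes $(1+|x|^2)^qe_{(1:x)}$. Define
\begin{equation}\label{M}
M_{2q}=\beta_q,\qquad M_{2q+1}=\beta_q+2q+1=\frac12(3q^2+q+4).
\end{equation}

\noindent{\bf Theorem 7.} Let $D\ge2$, and let $\Omega\subset\R^2$ be a region with
nonempty interior. There is a smooth positive weight on $\Omega$ for which every
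formula of degree $D$ has at least $M_D$ nodes. The same holds for all weights
whose moment functionals are sufficiently close to that of this one.

\noindent{\bf Proof.} Let $D=2q$ or $2q+1$. Take the form of theorem 4 with $k=q$,
in a chart containing all its zeros. Let $\lambda_0\in{\cal P}_D^*$ be the sum of
the evaluations at these zeros. If $D$ is even put $\theta=0$. If $D$ is odd,
choose $\theta\in{\cal P}_D^*$ vanishing on ${\cal P}_{2q}$, such that the binary
form
\[
g(\xi)=\theta\bigl((\xi\cdot x)^D\bigr)
\]
is a product of $D$ pairwise nonproportional real linear forms. We claim that
$\lambda_0+\theta$ has an open neighborhood ${\cal U}$ in which no functional has
a formula with fewer than $M_D$ nodes.

Otherwise there is a sequence of formulae, with a fixed number $N<M_D$ of nodes,
whose functionals tend to $\lambda_0+\theta$. Pass to a subsequence in which each
node $x_\alpha$ converges in $\RP$ and each $w_\alpha(1+|x_\alpha|^2)^q$
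converges. On ${\cal P}_{2q}$, after equal nodes are merged and zero weights
dropped, the limit is a representation of $\lambda_0$. By the proof of theorem 5
there is only one. So at least $\beta_q$ nodes have finite limits, and the nodes
with finite limits contribute exactly $\lambda_0$ to the limit on all of
${\cal P}_D$. For even $D$ this is already a contradiction.

For odd $D$, at most $D-1$ nodes tend to infinity, and the sum
$\sum w_\alpha(\xi\cdot x_\alpha)^D$ over these nodes tends to $g$. Far enough
along the sequence, this sum has $D$ distinct real linear factors. By Rolle's
theorem, if a binary form of degree $m\ge2$ has $m$ distinct real linear factors,
then its derivative in any nonzero real direction has $m-1$. So no succession of
at most $D-1$ such derivatives annihilates the sum. But differentiating once in a
direction perpendicular to each $x_\alpha$ does annihilate it. This proves the
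claim.

Next, ${\cal U}$ contains the functional of a finitely supported positive
measure. For even $D$ take $\lambda_0$. For odd $D$ write
$g(\xi)=\sum_l(\xi\cdot v_l)^D$. This is possible because powers span the binary
forms, and real coefficients can be absorbed into the $v_l$. Add to $\lambda_0$
masses $h^D$ at the points $v_l/h$. As $h\downarrow0$ the resulting functional
tends to $\lambda_0+\theta$.

Choose an invertible affine image of $\Omega$ whose interior contains the support
of this measure. Replace the point masses by narrow smooth bumps, and add a small
positive multiple of $e^{-|x|^2}$. This gives a positive weight on the image of
$\Omega$ with moment functional in ${\cal U}$. An affine change of variables
preserves degrees and numbers of nodes, so we can carry the weight back to
$\Omega$. $\bullet$

The next theorem shows that no number larger than $M_D$ has this property when
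$D\ge8$.

\noindent{\bf Theorem 8.} For each $D\ge8$ there is a set
${\cal E}_D\subset{\cal P}_D^*$ of Lebesgue measure zero such that every weight
with moment functional outside ${\cal E}_D$ has a formula of degree $D$ with at
most $M_D$ nodes.

\noindent{\bf Proof.} Let $D=2q$ or $2q+1$. Let ${\cal E}_D$ consist of the
functionals which restrict on ${\cal P}_{2q}$ to an element of ${\cal C}_q$, but
have no formula with at most $M_D$ nodes. This set is semialgebraic, hence
measurable. We show that it is null.

\noindent{\em Even degree.} By theorem 5, each $\lambda\in{\cal C}_q$ has a
representation with at most $\beta_q$ nodes in $\RP$. Almost every rotation in
$SO(3)$ moves all these nodes off the line at infinity, and so takes $\lambda$ to
a point outside ${\cal E}_{2q}$. Rotations preserve both ${\cal C}_q$ and Lebesgue
measure on ${\cal H}_{2q}^*$. By Fubini's theorem ${\cal E}_{2q}$ is null.

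\noindent{\em Odd degree.} Write a functional as $(\lambda,\theta)$, where
$\lambda$ acts on ${\cal P}_{2q}$ and $\theta$ on binary forms of degree $D$. By
the even case and Sard's theorem, almost every $\lambda\in{\cal C}_q$ has a
formula with $N\le\beta_q$ nodes at which the map from nodes and weights to
${\cal P}_{2q}^*$ is a submersion. Fix such a $\lambda$. Each $\lambda'$ near
$\lambda$ then has an $N$-node formula depending smoothly on $\lambda'$. Let
$\tau(\lambda')$ be the functional this formula defines on binary forms of degree
$D$.

For $v=(v_1,\ldots,v_D)\in(\R^2)^D$ and $h>0$, consider additional nodes $v_l/h$
with weights $h^D$. On binary forms of degree $D$ they give $\Psi(v)$, the sum of
the evaluations at the $v_l$. On ${\cal P}_{2q}$ they give $h\Lambda(v,h)$, where
$\Lambda$ is polynomial in $v$ and $h$. We obtain a formula for
$(\lambda,\theta)$ with at most $\beta_q+D$ nodes if, for some small $h>0$, we can
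solve
\begin{equation}\label{top}
\Psi(v)+\tau\bigl(\lambda-h\Lambda(v,h)\bigr)=\theta.
\end{equation}

Almost every functional $\theta'$ on binary forms of degree $D$ is a value of
$\Psi$. To see this, fix pairwise nonproportional real linear forms
$\ell_1,\ldots,\ell_{D-1}$. There is a real linear form $\ell_D\ne0$ with
$\theta'(\ell_1\cdots\ell_D)=0$. Unless $\theta'$ lies in one of $D-1$ fixed
hyperplanes, $\ell_D$ is proportional to none of the others. Evaluations at
nonzero vectors on the $D$ lines $\ell_l=0$ then have common kernel spanned by
$\ell_1\cdots\ell_D$. So $\theta'$ is a real combination of these evaluations, and
since $D$ is odd the coefficients can be absorbed into the vectors.

By Sard's theorem, for almost every $\theta$ the functional
$\theta-\tau(\lambda)$ is therefore the value of $\Psi$ at a point where $\Psi$ is
a submersion. This solves (\ref{top}) at $h=0$, and the implicit function theorem
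solves it for small $h>0$. Fubini's theorem completes the proof. $\bullet$

\subsection{Discussion and Consequences}

Given a weight in the plane, let $A_1,A_2$ be the matrices, in an orthonormal
basis of ${\cal P}_q$, of multiplication by $x_1,x_2$ followed by orthogonal
projection onto ${\cal P}_q$. They have size $n=\frac12(q+1)(q+2)$. A
{\em compatible extension} is a pair of commuting real symmetric $N\times N$
matrices $\tilde A_1,\tilde A_2$ with top left blocks $A_1,A_2$, such that
$\tilde A_i(p,0)=(x_ip,0)$ for all $p\in{\cal P}_{q-1}$. By theorems 9--11 of
\cite{dst}, the least size of a compatible extension equals the least number of
nodes in a formula of degree $2q+1$.

\noindent{\bf Theorem 9.} For $q\ge1$, let $N_q$ be the maximum, over all weights
in the plane, of the least size of a compatible extension. Then
\[
3n-4q-1\le N_q\le3n-3q-2.
\]
For $q\ge4$, size at most $3n-4q-1$ suffices outside a null set of moment
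functionals.

\noindent{\bf Proof.} We have $M_{2q+1}=3n-4q-1$, so the lower bound and the last
statement are theorems 7 and 8. Corollary 8.4 of \cite{rs} gives every weight in
the plane a formula of degree $2q+1$ with at most $\beta_{q+1}=3n-3q-2$ nodes.
$\bullet$

\noindent{\bf Notes:} (1) Theorem 7 and the bound of \cite{rs} show that the
largest number of nodes that a weight in the plane can require in degree $D$ is
\[
\frac38D^2+O(D)=\Bigl(\frac34+o(1)\Bigr)\dim{\cal P}_D.
\]
This is asymptotically $\frac94$ times the number suggested by counting
parameters. The count fails by this factor on an open set of moment data, so the
failure is not caused by a degeneracy.

\noindent(2) Any two symmetric $n\times n$ matrices have symmetric commuting
extensions of size $2n$, by the block circulant construction in \cite{dst}.
Theorem 9 shows that, for large $q$, no construction of that size can always meet
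the compatibility condition.

\section{Examples}

\subsection{Forms of degrees six and ten}

For $k=3$, after a real M\"obius change of the variable $x$, the function of
lemma 2 can be taken to be
\[
R(x)=\frac{x(x-\alpha)^2}{(\alpha x+1)^2},\qquad \alpha=\sqrt{9+6\sqrt3}.
\]
Indeed, if $0<a<1$ and $a+1/a=2+2\sqrt3$, then
\[
x(x-\alpha)^2-(\alpha x+1)^2=(x-a)^2(x-a^{-2}),
\]
and $R(-1/x)=-1/R(x)$. The cubic $\Gamma=0$ has its solitary node at
$\{a,-1/a\}$. The sextic $G=0$ meets it doubly at nine real points. Theorem 2
gives the classical ten zeros.

The first new case is $k=5$. The quintic has the six solitary nodes
\[
\{a_2,a_4\},\quad\{b_1,b_3\},\quad\{a_1,b_2\},\quad\{a_1,b_4\},\quad
\{a_3,b_2\},\quad\{a_3,b_4\}.
\]
The conic and the four lines contribute fifteen points $r_i$, and the two squared
lines contribute ten more. We obtain a nonnegative form of degree ten with
exactly $31$ zeros.

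\subsection{Formulae of low degree in the plane}

The following table compares the parameter count, the number $M_D$, and the upper
bound of \cite{rs}. By theorem 7, at least $M_D$ nodes are necessary for some
weights in every column. From $D=9$ on, $M_D$ nodes also suffice for almost all
moment data.
\begin{center}
\begin{tabular}{l|rrrrrrr}
degree $D=2q+1$ & 5&7&9&11&13&15&17\\ \hline
$\lceil\frac13\dim{\cal P}_D\rceil$ & 7&12&19&26&35&46&57\\
$M_D$ & 9&17&28&42&59&79&102\\
$\beta_{q+1}$ & 10&19&31&46&64&85&109
\end{tabular}
\end{center}
For the Gaussian weight, formulae with $26,35,46,57$ nodes were computed in
\cite{dst}. The table shows how far other weights can be from this behavior. It
also shows that the construction of seven-point formulae of degree five in
\cite{dst} cannot succeed for every weight, since some weights need at least nine
nodes.

\section{Summary and open questions}

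Theorem 4 shows that Petrovsky's bound is the exact maximum number of zeros of a
nonnegative ternary form with finitely many zeros, in every degree. Theorem 5
shows that from degree eight on it is also the exact Carath\'eodory number of the
projective plane. Theorems 6 to 9 give the resulting worst cases for cubature and
for compatible commuting extensions.

We have not shown that the exceptional set in theorem 8 contains no moment
functional of a weight. In even degree the only issue is whether the nodes
supplied by theorem 5 can always be kept off a prescribed line. In degree $2q+1$,
theorem 9 shows that an exceptional weight could need at most $q-1$ further
nodes.

Our upper bounds in the plane allow nodes outside the region of integration. It
would be useful to know the exact worst case for the triangle, the square and the
disc when the nodes must lie inside. This involves polynomials that are
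nonnegative only on the region.

Finally, the weights in theorems 6 and 7 are concentrated near finite sets. They
say nothing about the exact minimum for a particular weight, such as the uniform
weight on the sphere, for which much smaller formulae exist (see \cite{cy} for
recent bounds). How does the worst case change when the ratio of the largest to
the smallest value of the weight is bounded independently of the degree?

\end{document}
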